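\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\av}{\mathbb E}
\newcommand{\cn}{\mathcal N}
\newcommand{\cg}{\mathcal G}
\newcommand{\cf}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\lhom}{\leqslant_{\rm hom}}
\newcommand{\las}{\leqslant_{\rm as}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}

\begin{document}
\title[Rank functions and asymptotic degenerations]
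{Rank functions and asymptotic degenerations for wild quivers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{16G20, 16G60, 14L30, 15A03, 46L10}

\begin{abstract}
For tame quivers, orbit closures of representations are described by inequalities between dimensions of Hom spaces. We show that, for every wild quiver over $\C$, this description fails even asymptotically: it is not restored by taking large direct sums, allowing errors of sublinear dimension and adding an arbitrary common summand. Equivalently, the path algebra has a Sylvester rank function which is not a limit of rank functions of finite dimensional modules. Thus the analogue for ranks of Connes' embedding problem has a negative answer. Both results come from an explicit finite system of noncommutative equations. It has a solution in a finite von Neumann algebra, but complex matrices cannot satisfy it even up to errors of small relative rank.
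\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a finite dimensional algebra over $\C$, and let $M,N$ be $A$-modules with the same dimension vector. We write\footnote{This is the convention of \cite{DD}. Most papers on degenerations use the opposite order.} $N\leq M$ if $M$ degenerates to $N$, that is, if $N$ lies in the orbit closure of $M$. By semicontinuity, this implies
$$\dim\Hom_A(M,X)\leq\dim\Hom_A(N,X)\quad\text{for all modules }X.$$
These inequalities define the {\it Hom order} $N\lhom M$. A basic problem is to determine how much of the geometry they remember.

For nilpotent representations of a cyclic quiver, the two orders agree with each other and with the order generated by extensions. Deng and Du \cite[3.2, 6.1]{DD} use this to make the order independent of the field, on the way to their monomial bases of quantum affine $\mathfrak{sl}_n$. The Hom order also describes degenerations for Dynkin and Euclidean quivers \cite{Bo1,Bo2} and for representation-finite algebras \cite{Zw1}. In general it does not, by an example of Carlson in \cite{Ri}; see \cite{DKMV,DM} for matrix tuples. In that example, however, $N\oplus Z\leq M\oplus Z$ for some $Z$. Whether such a {\it virtual} degeneration always exists is a question going back to \cite{Ri}; see \cite{Sm}.

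We shall consider a much weaker requirement. We write $N\las M$, and call $N$ an {\it asymptotic degeneration} of $M$, if for every $\varepsilon>0$ there are an integer $r\geq1$ and modules $M',N',Z$ such that
$$rN\oplus N'\oplus Z\leq rM\oplus M'\oplus Z,\qquad \dim M'=\dim N'\leq\varepsilon r.$$
No bound is imposed on $Z$. This relation still implies $N\lhom M$, and the converse turns out to be an approximation problem.

Recall that a (Sylvester module) {\it rank function} on $A$ assigns a real number $\chi(Y)\geq0$ to each isoclass of modules, is additive on direct sums, and satisfies $\chi(A)=1$ and
$$\chi(Z)\leq\chi(Y)\leq\chi(X)+\chi(Z)\quad\text{for each exact }0\to X\to Y\to Z\to0;$$
see \cite[Ch.~7]{Sc} and \cite{CB}. Every module $X\neq0$ gives the rank function $\chi_X=\dim\Hom_A(-,X)/\dim X$. We call $\chi$ {\it approximable} if it is a pointwise limit of functions $\chi_X$. Such limits are studied, over finite fields, in \cite{El}. We shall see that $\las$ and $\lhom$ coincide if and only if all rank functions on $A$ are approximable. The latter condition is the analogue for ranks of Connes' embedding problem for traces, which was answered negatively in \cite{JNVWY}.

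Our main result is the following (see \S6, where the term {\it finitely controlled wild} is recalled).

\begin{thm}\label{MAIN}
Let $A$ be the path algebra over $\C$ of a wild quiver without oriented cycles or, more generally, a finitely controlled wild $\C$-algebra.

(1) There is a rank function on $A$ which is not approximable.

(2) There are $A$-modules $M,N$ with $N\lhom M$ such that $N$ is not an asymptotic degeneration of $M$.
\end{thm}

The theorem comes from an explicit system of equations. Let $\F$ be the field with $81$ elements, let $H=\F\times\F$, and put $d(s)=(s,s^2)\in H$ for $s\in\F$. Fix a root $t$ of modulus $1$ of the polynomial
\begin{equation}\label{salem}
T^4-10T^3+10T^2-10T+1.
\end{equation}
Put $\tau_0=t$ and $\tau_s=1$ for $s\neq0$. In the free algebra on the letters $x_i,y_i,z_i$ ($i\in H$), consider the elements
$$R_{i,s}=z_{i+2d(s)}\,y_{i+d(s)}\,x_i-\tau_s\qquad(i\in H,\ s\in\F).$$

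\begin{thm}\label{EQ}
(1) If arbitrary complex $n\times n$ matrices are substituted for the letters, then
$$\max_{i,s}\rk R_{i,s}\geq\frac n{1204}\qquad\text{and}\qquad\sum_{i,s}\rk R_{i,s}\geq n.$$

(2) The equations $R_{i,s}=0$ have a solution in unitary elements of a non-zero von Neumann algebra with a faithful normal tracial state.
\end{thm}

In particular, the algebra $\Lambda$ defined by these equations has a von Neumann rank function, but no non-zero quotient of $\Lambda$ is linear sofic in the sense of \cite{AP}. Algebras which are not linear sofic were known. They include those which are not stably finite, such as the recent group algebra of \cite{OA}, and a stably finite example of Greenfeld. Such examples do not by themselves give a non-approximable rank function, since they need not have a faithful rank function at all. We know of no earlier non-approximable rank function on an algebra over a field. Our proof does not use \cite{JNVWY}.

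The idea is to show that matrices which nearly satisfy the equations with $s\neq0$ can be made nearly unitary. Then $z_iy_ix_i$ cannot have a large eigenvalue with large multiplicity. On the other hand, ranks of matrices are invariant under field automorphisms of $\C$, and $t$ has a large conjugate. The first step uses balanced metrics as in Kempf--Ness theory (see \cite{Ki}) and Garland's method \cite{Ga,Zu}; for non-linear versions of that method see \cite{IN}. Central extensions and expansion were combined to obstruct other kinds of approximation in \cite{DGLT,GT}. What is new here is Lemma \ref{TRI}, in which the error is measured by its rank alone, and its use together with Galois conjugation.

The sections are arranged as follows. In \S2 we describe asymptotic degenerations by rank functions. In \S3 we prove two inequalities for representations of the cyclic quiver with three vertices. They are averaged in \S4 to give Theorem \ref{EQ}(1). The unitary solution is constructed in \S5, and Theorem \ref{MAIN} is proved in \S6. The last section compares the order relations for an arbitrary quiver without oriented cycles.

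\medskip\noindent
{\bf Some notation.} Modules are finite dimensional left modules unless stated otherwise, and $rM$ is the direct sum of $r$ copies of $M$. We denote by $\|\cdot\|$ the Hilbert--Schmidt norm on operators, and by $\av$ the average over a finite index set.

\section{Rank functions and asymptotic degenerations}

By \cite{Ri,Zw2}, a module $Y$ degenerates to $Y'$ if and only if there is an exact sequence
\begin{equation}\label{RZ}
0\to U\to Y\oplus U\to Y'\to0 .
\end{equation}
Moreover, the middle term of a short exact sequence degenerates to the direct sum of its end terms \cite[1.1]{Bo2}.

Let $\cg$ be the Grothendieck group of $A$-modules with respect to direct sums. We extend rank functions, and the functions $\dim\Hom_A(-,X)$, linearly to $\cg$. Note that $\chi(Y)\leq\dim Y$, since $Y$ is a quotient of $(\dim Y)A$. The following result is obtained by the Hahn--Banach argument of \cite{GH}.

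\begin{prop}\label{DUAL}
Let $M,N$ have the same dimension vector. Then $N\las M$ if and only if $\chi(M)\leq\chi(N)$ for every rank function $\chi$.
\end{prop}

\begin{proof}
The sequence (\ref{RZ}) gives $\chi(Y)\leq\chi(Y')$. Hence $N\las M$ implies $\chi(M)\leq\chi(N)+\varepsilon$ for every $\varepsilon>0$.

For the converse, let $\cg^+\subset\cg$ be the monoid of all elements
\begin{equation}\label{cone}
([X]+[Z]-[Y])+([Y']-[Z']),
\end{equation}
where $0\to X\to Y\to Z\to0$ and $0\to U\to Y'\to Z'\to0$ are exact. Put $u=[A]$ and
$$p(g)=\inf\{\,s/r\mid r\geq1,\ s\in\mathbb Z,\ rg+su\in\cg^+\}\qquad(g\in\cg).$$
The monoid $\cg^+$ contains $[Y]$ and $(\dim Y)u-[Y]$ for every $Y$, and the dimension is non-negative on it. So $p$ is finite and $p(\pm u)=\mp1$. Also $p$ is subadditive and positively homogeneous, and thus extends to $\cg\otimes\Q$.

Let $g=[N]-[M]$. There is a $\Q$-linear function $\ell:\cg\otimes\Q\to\mathbb R$ with $\ell\leq p$ and $\ell(g)=p(g)$. Then $-\ell$ is non-negative on $\cg^+$ and takes the value $1$ at $u$, so it is a rank function. Our hypothesis now gives $p(g)\leq0$. Hence, for every $\varepsilon>0$, some $rg+su$ with $s\leq\varepsilon r$ has the form (\ref{cone}). Comparing dimensions, we find $\dim U=s\dim A$; in particular $s\geq0$.

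Let $I$ be an injective envelope of $U$, so that $\dim I\leq s(\dim A)^2$. The push-out of $U\to Y'$ and $U\to I$ yields an exact sequence
$$0\to Y'\to I\oplus Z'\to I/U\to0 .$$
Let $0\to X''\to Y''\to Z''\to0$ be the direct sum of this sequence and $0\to X\to Y\to Z\to0$. With $M'=I$ and $N'=sA\oplus I/U$, the equality of $rg+su$ and (\ref{cone}) becomes
$$rN\oplus N'\oplus Y''\cong rM\oplus M'\oplus X''\oplus Z''.$$
The right hand side is a degeneration of $rM\oplus M'\oplus Y''$. Since $\dim M'=\dim N'\leq\varepsilon r(\dim A)^2$, we obtain $N\las M$.
\end{proof}

\begin{cor}\label{APP}
The relations $\las$ and $\lhom$ coincide if and only if every rank function on $A$ is approximable.
\end{cor}

\begin{proof}
By definition, $N\lhom M$ means that $\chi_X(M)\leq\chi_X(N)$ for all $X$. So the ``if'' part follows from Prop.~\ref{DUAL}.

Suppose that $\chi$ is not approximable. There are modules $Y_1,\dots,Y_l$ such that $(\chi(Y_j))_j$ is not in the closure of the set of all $(\chi_X(Y_j))_j$. This closure is compact, and it is convex because we may take direct sums of modules $X$. Separate it from $(\chi(Y_j))_j$ by a hyperplane with rational coefficients, and absorb the constant term using $\chi(A)=1$. This gives modules $M_0,N_0$ with $\chi(M_0)>\chi(N_0)$ such that
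$$f(X):=\dim\Hom_A(N_0,X)-\dim\Hom_A(M_0,X)\geq0\quad\text{for all }X.$$

It remains to adjust the dimension vectors. Let $I$ be an indecomposable injective module and $X$ an indecomposable module. A map $I\to X$ which does not kill $\soc I$ is an isomorphism. So $\dim\Hom_A(I,X)-\dim\Hom_A(I/\soc I,X)$ is $1$ if $X\cong I$, and is $0$ otherwise. Put
$$M=M_0\oplus\bigoplus_I f(I)\,I,\qquad N=N_0\oplus\bigoplus_I f(I)\,(I/\soc I).$$
Then $\dim\Hom_A(N,X)-\dim\Hom_A(M,X)$ is $0$ if $X$ is injective, and is $f(X)$ for all other indecomposable $X$. Hence $M,N$ have the same dimension vector and $N\lhom M$. Since $\chi(I)\geq\chi(I/\soc I)$, we still have $\chi(M)>\chi(N)$. By Prop.~\ref{DUAL}, $N\las M$ fails.
\end{proof}

\begin{example}\label{VN}
Let $\cn$ be a von Neumann algebra with a faithful normal tracial state. By \cite[Thm 0.6]{Lu}, every right $\cn$-module has a dimension $\dim_\cn\in[0,\infty]$, which is additive on short exact sequences and satisfies $\dim_\cn\cn=1$. If $W$ is an $A$-$\cn$-bimodule with $0<\dim_\cn W<\infty$, then left exactness of $\Hom$ shows that
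$$\chi_W=\dim_\cn\Hom_A(-,W)/\dim_\cn W$$
is a rank function on $A$.
\end{example}

\section{Hermitian representations of a cyclic quiver}

Let $g$ be a linear map between two Hermitian spaces of dimension $n$, with singular values $\sigma_1,\dots,\sigma_n$. We define self-adjoint operators on its source and on its target by
$$c^-(g)=(1-g^*g)(1+g^*g)^{-1},\qquad c^+(g)=(gg^*-1)(gg^*+1)^{-1}.$$
They have opposite eigenvalues. The {\it energy} of $g$ is
$$e(g)=\|c^-(g)\|^2=\|c^+(g)\|^2=\sum_{l=1}^n\Bigl(\frac{1-\sigma_l^2}{1+\sigma_l^2}\Bigr)^2 .$$
It vanishes if and only if $g$ is unitary.

Throughout this section, $g_j:V_j\to V_{j+1}$ ($j\in\mathbb Z/3\mathbb Z$) is a representation of the cyclic quiver with three vertices by Hermitian spaces of dimension $n$. We put
$$E=\sum_j e(g_j),\qquad S=\sum_j\tr\bigl(c^-(g_{j+1})\,c^+(g_j)\bigr).$$

\begin{lem}\label{TRI}
We have $S\geq\frac16E-\frac92\rk(g_3g_2g_1-1)$.
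\end{lem}

\begin{proof}
Let $r=\rk(g_3g_2g_1-1)$, $\alpha_j=(1+g_j^*g_j)^{-1/2}$ and $\beta_j=g_j\alpha_j$. Then
\begin{equation}\label{ab}
\alpha_j^2+\beta_j^*\beta_j=1,\qquad \alpha_j^2=\tfrac12(1+c^-(g_j)),\qquad \beta_j\beta_j^*=\tfrac12(1+c^+(g_j)).
\end{equation}
Let $V$ be the orthogonal sum of $V_1,V_2,V_3$. Define $J:V\to V$ by
$$Jv=\alpha_jv-\beta_jv\in V_j\oplus V_{j+1}\qquad(v\in V_j),$$
and put $T=J^*J-1$.

By (\ref{ab}), $J$ is isometric on each $V_j$. So $JJ^*$ is a sum of three orthogonal projections, and the eigenvalues of $T$ lie in $[-1,2]$. A vector $(v_j)_j$ lies in $\Ker J$ if and only if the vectors $u_j=\alpha_jv_j$ satisfy $u_{j+1}=g_ju_j$ for all $j$. Hence $-1$ is an eigenvalue of $T$ with multiplicity $n-r$. The polynomial
$$f(\nu)=(\nu-\tfrac12)^2(2-\nu)=-\nu^3+3\nu^2-\tfrac94\nu+\tfrac12$$
is non-negative on $[-1,2]$, and $f(-1)=\frac{27}4$. Therefore
\begin{equation}\label{low}
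\tr f(T)\geq\tfrac{27}4(n-r).
\end{equation}

We now compute this trace. The diagonal blocks of $T$ vanish, and its block from $V_j$ to $V_{j+1}$ is $-\alpha_{j+1}\beta_j$. The remaining blocks are the adjoints of these. So $\tr T=0$. By (\ref{ab}) and $\tr c^-(g)+\tr c^+(g)=0$, we have
$$\tr T^2=2\sum_j\tr(\alpha_{j+1}^2\beta_j\beta_j^*)=\tfrac12(3n+S).$$
With $w_j=2\beta_j\alpha_j$, we also have
$$-\tr T^3=6\operatorname{Re}\tr(\alpha_1\beta_3\,\alpha_3\beta_2\,\alpha_2\beta_1)=\tfrac34\operatorname{Re}\tr(w_3w_2w_1).$$
Since $w_j^*w_j=1-c^-(g_j)^2$, each $w_j$ is a contraction with $\|w_j\|^2=n-e(g_j)$. Thus $|\tr(w_3w_2w_1)|\leq\frac12(\|w_j\|^2+\|w_{j+1}\|^2)$ for every $j$. Averaging over $j$ gives $|\tr(w_3w_2w_1)|\leq n-\frac13E$. Consequently,
$$\tr f(T)\leq\tfrac34\bigl(n-\tfrac13E\bigr)+\tfrac32(3n+S)+\tfrac32n=\tfrac{27}4n-\tfrac14E+\tfrac32S.$$
Together with (\ref{low}), this proves the lemma.
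\end{proof}

\begin{lem}\label{EIG}
If $\lambda\in\C$ and $|\lambda|>8$, then $\dim\Ker(g_3g_2g_1-\lambda)\leq\frac{25}9E$.
\end{lem}

\begin{proof}
Let $m_j$ be the number of singular values of $g_j$ which exceed $2$. Each of them contributes at least $\frac9{25}$ to $e(g_j)$. There is a subspace $U_j\subset V_j$ of codimension $m_j$ on which $g_j$ has operator norm at most $2$. The subspace
$$\{v\in U_1\mid g_1v\in U_2,\ g_2g_1v\in U_3\}$$
has codimension at most $m_1+m_2+m_3\leq\frac{25}9E$. On it $g_3g_2g_1$ has operator norm at most $8$, so it meets $\Ker(g_3g_2g_1-\lambda)$ trivially.
\end{proof}

\section{Balanced metrics and a rank inequality}

Let $x_i,y_i,z_i$ ($i\in H$) be invertible $n\times n$ matrices. We regard them as maps
$$x_i:V_1\to V_2,\qquad y_i:V_2\to V_3,\qquad z_i:V_3\to V_1$$
between three copies of the standard Hermitian space $\C^n$. The group $GL_n(\C)^3$ acts by change of bases. This action conjugates every product $z_ky_jx_i$, so it preserves the rank of $z_ky_jx_i-\lambda$ for every scalar $\lambda$. We put
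$$\begin{aligned}
\mu_1&=\av_i\,c^+(z_i)+\av_i\,c^-(x_i),\\
\mu_2&=\av_i\,c^+(x_i)+\av_i\,c^-(y_i),\\
\mu_3&=\av_i\,c^+(y_i)+\av_i\,c^-(z_i).
\end{aligned}$$

\begin{lem}\label{BAL}
For every $\eta>0$ there is a change of bases after which $\|\mu_j\|\leq\eta$ for $j=1,2,3$.
\end{lem}

\begin{proof}
For an invertible matrix $g$ with singular values $\sigma_l$, put
$$\varphi(g)=\log\det(1+g^*g)-\tfrac12\log\det(g^*g)=\sum_l\log(\sigma_l+\sigma_l^{-1})\geq0 .$$
If $h$ is self-adjoint, then
$$\frac d{du}\Big|_{u=0}\varphi(ge^{-uh})=\tr(h\,c^-(g)),\qquad
\frac d{du}\Big|_{u=0}\varphi(e^{uh}g)=\tr(h\,c^+(g)).$$
For $\gamma=(\gamma_1,\gamma_2,\gamma_3)\in GL_n(\C)^3$, define
$$\Phi(\gamma)=\av_i\bigl(\varphi(\gamma_2x_i\gamma_1^{-1})+\varphi(\gamma_3y_i\gamma_2^{-1})+\varphi(\gamma_1z_i\gamma_3^{-1})\bigr).$$
The derivative of $\Phi$ along the curve which replaces $\gamma_j$ by $e^{uh}\gamma_j$ is $\tr(h\mu_j)$, where $\mu_j$ is computed after the change of bases $\gamma$.

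Give the group the right invariant Riemannian metric defined by $\|\cdot\|$. It is complete and $\Phi\geq0$, so the function $\Phi(\gamma)+\eta\operatorname{dist}(1,\gamma)$ attains a minimum. The above curve has speed $\|h\|$. Hence, at the minimum, $\tr(h\mu_j)\geq-\eta\|h\|$ for all $h$. Now take $h=-\mu_j$.
\end{proof}

\begin{lem}\label{MIX}
Let $a_i,b_i$ ($i\in H$) be vectors in a real Hilbert space, with averages $\bar a,\bar b$, and let $\kappa\in\{1,2\}$. Then
$$\av_{i,\,s\neq0}\langle a_i,b_{i+\kappa d(s)}\rangle\leq\tfrac14\|\bar a+\bar b\|^2+\tfrac1{16}\av_i\bigl(\|a_i\|^2+\|b_i\|^2\bigr).$$
\end{lem}

\begin{proof}
The operator which averages a function on $H$ over its translates by $\kappa d(s)$, $s\neq0$, is diagonal in the basis of characters. Its eigenvalue at a non-trivial character has the form
$$\frac1{80}\sum_{s\neq0}\psi(\alpha s+\beta s^2),\qquad(\alpha,\beta)\neq(0,0),$$
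where $\psi$ is a non-trivial additive character of $\F$. The sum over all $s\in\F$ is $0$ if $\beta=0$, and is a Gauss sum of modulus $9$ otherwise. So the eigenvalue has modulus at most $\frac{10}{80}=\frac18$. The left hand side is therefore at most
$$\langle\bar a,\bar b\rangle+\tfrac18\bigl(\av_i\|a_i-\bar a\|^2\bigr)^{1/2}\bigl(\av_i\|b_i-\bar b\|^2\bigr)^{1/2}.$$
Since $\langle\bar a,\bar b\rangle\leq\frac14\|\bar a+\bar b\|^2$, the lemma follows.
\end{proof}

\begin{prop}\label{RIG}
Let $x_i,y_i,z_i$ be invertible and $|\lambda|>8$. Then
$$\av_i\dim\Ker(z_iy_ix_i-\lambda)\leq300\,\av_{i,\,s\neq0}\rk R_{i,s}.$$
\end{prop}

\begin{proof}
Fix $\eta>0$ and change bases as in Lemma \ref{BAL}. Put
$$\bar r=\av_{i,\,s\neq0}\rk R_{i,s},\qquad \bar E=\av_i\bigl(e(x_i)+e(y_i)+e(z_i)\bigr).$$
Let $\bar S$ be the average, over $i\in H$ and $s\neq0$, of the number $S$ attached in \S3 to the representation $(x_i,y_{i+d(s)},z_{i+2d(s)})$. The corresponding average of $E$ is $\bar E$. So Lemma \ref{TRI} gives
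$$\bar S\geq\tfrac16\bar E-\tfrac92\bar r.$$
On the other hand, $\bar S$ is a sum of three terms, one for each $V_j$. We estimate them by Lemma \ref{MIX}, with $\kappa=2$ for $V_1$ and $\kappa=1$ for $V_2,V_3$. Each matrix occurs at two vertices, so
$$\bar S\leq\tfrac14\sum_j\|\mu_j\|^2+\tfrac18\bar E\leq\tfrac34\eta^2+\tfrac18\bar E.$$
It follows that $\bar E\leq108\,\bar r+18\eta^2$. Now apply Lemma \ref{EIG} to the representations $(x_i,y_i,z_i)$, average over $i$, and let $\eta$ tend to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{EQ}(1)]
The roots of (\ref{salem}) are the solutions of $T+T^{-1}=5\pm\sqrt{17}$. The minus sign gives two non-real roots of modulus $1$, and the plus sign gives a real root $\lambda>9$. The field $\Q(t)$ is not real and contains $\sqrt{17}$, so the polynomial is irreducible over $\Q$. Hence some field automorphism of $\C$ sends $t$ to $\lambda$. Applying it to the entries of a matrix does not change the rank.

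Put $r_0=\av_i\rk R_{i,0}$ and $r_1=\av_{i,\,s\neq0}\rk R_{i,s}$. If all the matrices are invertible, then Prop.~\ref{RIG}, applied to their images under the automorphism, gives
$$n\leq r_0+300\,r_1.$$
In general, each of $x_i,y_i,z_i$ has corank at most $\dim\Ker(z_iy_ix_i)\leq\rk R_{i,0}$. So each becomes invertible on adding a matrix of rank at most $\rk R_{i,0}$. This increases $r_0$ and $r_1$ by at most $3r_0$. Therefore
$$n\leq904\,r_0+300\,r_1.$$
Both assertions follow, the second because $|H|=6561>904$.
\end{proof}

\begin{example}
Determinants alone cannot give such an estimate. The equation $xy=\lambda yx$ with $|\lambda|\neq1$ has no solution in invertible matrices, by taking determinants. But if $x=\operatorname{diag}(\lambda,\dots,\lambda^n)$ and $y$ is the cyclic shift, then $xy-\lambda yx$ has rank at most $1$. It is the expansion in Lemma \ref{MIX} that excludes this behaviour for our equations.
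\end{example}

\section{Unitary solutions}

Let $\cf$ be the free group on the letters $x_i,y_i,z_i$. Let $\cR$ be the normal subgroup generated by the words
$$w_{i,s}=z_{i+2d(s)}\,y_{i+d(s)}\,x_i\qquad(i\in H,\ s\in\F).$$

\begin{lem}\label{ASP}
The group $\cR/[\cf,\cR]$ is free abelian with basis the classes of the $w_{i,s}$.
\end{lem}

\begin{proof}
Let $K$ be the $2$-complex of this presentation, with each $2$-cell an equilateral Euclidean triangle. The link of its unique vertex is a disjoint union of three bipartite graphs, one for each type of corner. Since multiplication by $2$ is an automorphism of $H$, each is isomorphic to the graph on two copies of $H$ with an edge from $i$ to $i+d(s)$ for every $i$ and $s$.

This graph has no multiple edges. It has no cycle of length $4$ either. Indeed, $d(s_1)-d(s_2)=d(s_3)-d(s_4)\neq0$ gives $s_1-s_2=s_3-s_4$ and $s_1+s_2=s_3+s_4$, whence $s_1=s_3$ as $\F$ has odd characteristic. So every cycle in the link has at least six edges, that is, length at least $2\pi$.

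By the link condition and the Cartan--Hadamard theorem \cite[II.5.2, II.5.6, II.4.1]{BH}, the universal cover of $K$ is contractible. Its cellular boundary map therefore identifies the $2$-chains with the $1$-cycles. The latter form the module $\cR/[\cR,\cR]$; see \cite[II.5]{Br}. Thus $\cR/[\cR,\cR]$ is a free $\mathbb Z[\cf/\cR]$-module on the $w_{i,s}$. Taking coinvariants proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{EQ}(2)]
By Lemma \ref{ASP}, there is a homomorphism $\theta$ from $\cR$ to the unit circle which is invariant under conjugation by $\cf$ and satisfies $\theta(w_{i,s})=\tau_s$. Here we use $|t|=1$. Extend $\theta$ by zero to $\cf$. The result is a normalised positive definite class function.

The GNS construction gives a von Neumann algebra $\cn$ with a faithful normal tracial state $\tr_\cn$, and a homomorphism $\pi$ from $\cf$ to its unitary group with $\tr_\cn\circ\,\pi=\theta$. For $a=\pi(w_{i,s})-\tau_s$ we have
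$$\tr_\cn(a^*a)=2-2\operatorname{Re}\bigl(\bar\tau_s\,\theta(w_{i,s})\bigr)=0 .$$
Hence $a=0$, as required.
\end{proof}

\section{Proof of Theorem 1.1}

We first treat one generalised Kronecker quiver. It has vertices $1,0$ and arrows from $1$ to $0$ denoted by $a_0$ and $a_\xi$, where $\xi$ runs through the letters $x_i,y_i,z_i$. Let $B$ be its path algebra. With $\cn$ and $\pi$ as in \S5, let $W$ be the $B$-$\cn$-bimodule with $W_1=W_0=\cn$, on which $a_0$ acts as the identity and $a_\xi$ as left multiplication by $\pi(\xi)$.

\begin{prop}\label{KRO}
There are $B$-modules $M_0,N_0$ such that
$$\dim\Hom_B(M_0,V)\leq\dim\Hom_B(N_0,V)$$
for all finite dimensional $V$, while $\dim_\cn\Hom_B(M_0,W)>\dim_\cn\Hom_B(N_0,W)$.
\end{prop}

\begin{proof}
Write $R_{i,s}=zyx-\tau_s$. For a representation $V$ of any dimension, define $L_{i,s}(V):V_1^3\to V_0^3$ by
$$(v_1,v_2,v_3)\longmapsto(a_xv_1-a_0v_2,\ a_yv_2-a_0v_3,\ a_zv_3-\tau_sa_0v_1).$$
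If $a_0$ is the identity, its kernel is isomorphic to the kernel of $R_{i,s}$. The functors $\Ker L_{i,s}(V)$, $\Ker a_0$ and $V_1$ are represented by finite dimensional modules $Z_{i,s}$, $Z_0$ and $P_1$. Indeed, $P_1$ is projective, and the others are cokernels of maps between projectives. Let $m=81^3$ be the number of pairs $(i,s)$, and put
$$M_0=\bigoplus_{i,s}Z_{i,s},\qquad N_0=(m-1)P_1\oplus3mZ_0 .$$
By Theorem \ref{EQ}(2), the $\cn$-dimensions of $\Hom_B(M_0,W)$ and $\Hom_B(N_0,W)$ are $m$ and $m-1$, respectively.

Now let $V$ be finite dimensional, with $n=\rk a_0$ and $k=\dim\Ker a_0$. Choose a complement $V'$ of $\Ker a_0$ in $V_1$, and a map $b:V_0\to V'$ such that $ba_0$ is the identity on $V'$. Let each letter $\xi$ act on $V'$ by $ba_\xi$, and let $r_{i,s}$ be the resulting rank of $R_{i,s}$. If we restrict $L_{i,s}(V)$ to $(V')^3$ and compose with $b$, we obtain a map of rank $2n+r_{i,s}$. Hence
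$$\dim\Ker L_{i,s}(V)\leq3(n+k)-(2n+r_{i,s})=n+3k-r_{i,s}.$$
Summing over $(i,s)$ and using Theorem \ref{EQ}(1), we get
$$\dim\Hom_B(M_0,V)\leq(m-1)n+3mk\leq\dim\Hom_B(N_0,V).\qedhere$$
\end{proof}

Now let $A$ be finitely controlled wild \cite{Ha,GP}. This means, in particular, that for our algebra $B$ there are a faithful exact $\C$-linear functor $\Psi$ from $B$-modules to $A$-modules and an $A$-module $C$ such that
\begin{equation}\label{ctrl}
\Hom_A(\Psi U,\Psi V)=\Psi\Hom_B(U,V)\oplus\Hom_A(\Psi U,\Psi V)_C
\end{equation}
for all $U,V$. Here the subscript denotes the maps which factor through a finite direct sum of copies of $C$. Path algebras of wild quivers without oriented cycles are strictly wild, that is, one can take $C=0$. Wild local algebras and wild algebras with radical square zero are also finitely controlled wild; see \cite[\S4]{GP}.

We have $\Psi\cong P\otimes_B-$ with $P=\Psi B$, and this formula extends $\Psi$ to modules of arbitrary dimension. As in \cite{GP}, we recover a $B$-module from its image by means of the functor
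$$\Theta X=\Hom_A(P,X)/\Hom_A(P,X)_C ,$$
which takes $A$-modules to $B$-modules.

For a map $u:Y\to Y'$ of finite dimensional $A$-modules, define $F_u(X)$ by the exact sequence
\begin{equation}\label{Fu}
0\to\Hom_A(\Coker u,X)\to\Hom_A(Y',X)\to\Hom_A(Y,X)\to F_u(X)\to0 .
\end{equation}
A basis of $\Hom_A(P,C)$ gives a map $v:P\to C'$, where $C'$ is a sum of copies of $C$, such that $\Theta=F_v$. So $\Theta$ commutes with direct limits. By (\ref{ctrl}) with $U=B$, the natural map $V\to\Theta\Psi V$ is bijective for finite dimensional $V$. Passing to direct limits, it is bijective for all $V$. In particular, $\Theta\Psi W\cong W$ as bimodules.

Let $aB\to bB\to Z\to0$ be a presentation of a $B$-module $Z$. It induces an exact sequence
$$0\to\Hom_B(Z,\Theta X)\to(\Theta X)^b\to(\Theta X)^a\to F_w(X)\to0,$$
where $w:aP\to bP\oplus aC'$ is formed from the presentation and $v$. Together with (\ref{Fu}), this yields an element $g_Z\in\cg$ such that
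$$\dim\Hom_B(Z,\Theta X)=\dim\Hom_A(g_Z,X)$$
for all finite dimensional $X$. The same formula holds for $X=\Psi W$ with $\dim_\cn$ in place of $\dim$, since only additivity was used. Note that $\dim_\cn\Psi W$ is finite, and that it is positive because $W$ is a subquotient of a finite sum of copies of $\Psi W$.

Put $g=g_{N_0}-g_{M_0}$. By Prop.~\ref{KRO}, we have $\chi_X(g)\geq0$ for all finite dimensional $X\neq0$. But the rank function $\chi_{\Psi W}$ of Example \ref{VN} is negative at $g$. So it is not approximable. This proves Theorem \ref{MAIN}(1), and part (2) follows from Cor.~\ref{APP}.\qed

\section{A comparison of order relations}

We can now say exactly for which quivers the Hom order describes degenerations, either exactly or asymptotically.

\begin{thm}\label{DICH}
Let $Q$ be a finite connected quiver without oriented cycles, and let $A=\C Q$. The following statements are equivalent:

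(1) $Q$ is a Dynkin or Euclidean quiver;

(2) $N\lhom M$ implies $N\leq M$;

(3) $N\lhom M$ implies $N\las M$;

(4) every rank function on $A$ is approximable.
\end{thm}

\begin{proof}
The implication (1)$\Rightarrow$(2) is due to Bongartz \cite{Bo1,Bo2}, and (2)$\Rightarrow$(3) is clear. Cor.~\ref{APP} gives (3)$\Rightarrow$(4), and Theorem \ref{MAIN} gives (4)$\Rightarrow$(1).
\end{proof}

\begin{rem}
(1) Theorem \ref{EQ}(1) holds over every field containing $\Q(t)$. Indeed, the entries of the matrices generate a finitely generated extension of $\Q(t)$, and this embeds in $\C$ over $\Q(t)$.

(2) The restriction to characteristic zero is needed in our proof at two places: the Hermitian metrics of \S\S3--4 and the trace of \S5. We do not know whether Theorem \ref{MAIN} holds in positive characteristic.

(3) Our rank function comes from a von Neumann algebra. It would be interesting to know whether there is a non-approximable rank function coming from a generic module in the sense of \cite{CB}, that is, from a matrix algebra over a division ring.
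\end{rem}

\end{document}
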